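\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
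\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\cemb}{\overset{c}{\hookrightarrow}}

\title[Banach isomorphism classes of $\mathrm{II}_1$ factors]
{Connes embeddable $\mathrm{II}_1$ factors form continuum many Banach isomorphism classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L10; Secondary 46B03, 46L07, 22D55}
\keywords{Isomorphic classification, complemented subspace, QWEP, property (T), seemingly injective algebra}

\begin{document}
\begin{abstract}
For $n\ge8$, we show that the von Neumann algebra of $\SL_n(\Z)$ is not isomorphic, as a Banach space, to a complemented subspace of any $B(\cH)$. This confirms, in a stronger isomorphic form, a conjecture of Pisier, who had proved that the free group factors are isomorphic to $B(\ell_2)$. We also construct continuum many Connes embeddable group factors that are pairwise nonisomorphic as Banach spaces. No QWEP von Neumann algebra with separable predual contains complemented copies of uncountably many of them. The maps in question are only assumed to be bounded and linear.
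\end{abstract}
\maketitle

\section{Introduction}

The spaces $\ell_p$ and $L_p(0,1)$ are not isomorphic for $1\le p<\infty$, $p\ne2$, whereas $\ell_\infty$ and $L_\infty(0,1)$ are isomorphic by a theorem of Pe\l czy\'nski~\cite{Pel}. The same contrast runs through the noncommutative theory. For finite $p\neq2$, the Banach space $L_p(M)$ remembers much about the von Neumann algebra $M$. Haagerup, Rosenthal and Sukochev~\cite{HRS} found thirteen isomorphism classes in the hyperfinite semifinite case. Huang and Sukochev~\cite{HS} recently proved that $L_p(M)$ separates type III from semifinite algebras. Gao, Huang and Zhu~\cite{GHZ} then obtained continuum many classes among hyperfinite type III algebras.

At $p=\infty$, where the space is the algebra itself, these distinctions disappear. Christensen and Sinclair~\cite{CS} showed that every infinite-dimensional injective factor with separable predual is isomorphic to $B(\ell_2)$. Pisier~\cite{Pisier} discovered that the same holds for the free group factors. More generally, it holds for every non-subhomogeneous QWEP algebra whose predual is separable and has the bounded approximation property. Here QWEP means being a quotient of a $C^*$-algebra with the weak expectation property. For a $\mathrm{II}_1$ factor with separable predual, this is equivalent to Connes embeddability~\cite{Kirchberg}.

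It is therefore natural to ask whether all Connes embeddable $\mathrm{II}_1$ factors with separable predual are the same Banach space. Pisier calls $M$ \emph{remotely injective} if its identity is a composition $M\xrightarrow{u}B(\cH)\xrightarrow{v}M$, with $u$ a normal contraction and $v$ a complete contraction. In \cite[Section~2]{Pisier} he puts forward
\begin{quote}
the conjecture that there are QWEP von Neumann algebras that are not remotely injective.
\end{quote}
If $u$ is also required to be unital and positive, he derives examples from Szankowski's theorem that $B(\ell_2)$ fails the approximation property. For general $u$, the failure of approximation properties gives no evident obstruction, precisely because $B(\ell_2)$ fails them too.

We write $X\cemb Y$ if the Banach space $X$ is isomorphic to a complemented subspace of $Y$. Equivalently, $\id_X=vu$ for some bounded linear maps $u:X\to Y$ and $v:Y\to X$. No weak$^*$ continuity, positivity or complete boundedness is assumed. The von Neumann algebra of a discrete group $G$ is denoted by $L(G)$.

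\begin{theorem}\label{thm:sl}
Let $n\ge8$. There is no Hilbert space $\cH$ such that $L(\SL_n(\Z))\cemb B(\cH)$.
\end{theorem}

These algebras are QWEP, since $\SL_n(\Z)$ is residually finite, so Pisier's conjecture follows. In particular, the factor $L(\SL_9(\Z))$ is not isomorphic as a Banach space to the hyperfinite $\mathrm{II}_1$ factor $R$ or to a free group factor. We know of no earlier example of two Connes embeddable $\mathrm{II}_1$ factors with separable preduals that are nonisomorphic as Banach spaces. Our second result gives as many as there can be.

\begin{theorem}\label{thm:continuum}
There is a family $(G_\alpha)$ of $2^{\aleph_0}$ Kazhdan groups, with each $L(G_\alpha)$ a Connes embeddable $\mathrm{II}_1$ factor, which has the following property. If $N$ is a QWEP von Neumann algebra with separable predual and $\cH$ is a Hilbert space, then
\[
L(G_\alpha)\cemb N\vt B(\cH)
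\]
holds for at most countably many $\alpha$. Consequently, the factors $L(G_\alpha)$ form $2^{\aleph_0}$ Banach isomorphism classes.
\end{theorem}

The bidual of $\ell_\infty$ is an injective Banach space. Its noncommutative counterpart fails: in the terminology of Oikhberg and Rosenthal~\cite{OR}, $B(\ell_2)^{**}$ is not mixed injective.

\begin{corollary}\label{cor:bidual}
Let $N$ and $\cH$ be as in Theorem~\ref{thm:continuum}. Neither $B(\ell_2)^{**}$ nor the tracial ultrapower $R^\omega$ is isomorphic to a complemented subspace of $N\vt B(\cH)$.
\end{corollary}

The proof has three parts. Section~\ref{sec:approx} turns a complemented embedding into approximate representations of a group $\Lambda$ which correlate with bounded maps defined on all of $L(\Lambda)$. Approximate representations need not be close to true ones, and this is the main difficulty. Section~\ref{sec:center} shows that a normal Kazhdan subgroup of $\Lambda$ nevertheless produces a partition of unity which $\Lambda$ approximately permutes. Section~\ref{sec:key} tests the bounded maps against this partition and obtains an obstruction.

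Several ideas come from earlier work. Section~\ref{sec:approx} uses the invariant vector argument behind Popa's intertwining technique~\cite{Popa}, and Connes's passage from densities to projections~\cite{Connes}. Section~\ref{sec:center} is a matrix analogue of Kun's expander decomposition~\cite{Kun} and of its use by Kun and Thom~\cite{KT}. We recall that the lifting of such commutants has been considered in connection with the hyperlinearity problem, notably by Alekseev and Thom. We claim no priority for Theorem~\ref{thm:center}, and we prove it in full. The test in Section~\ref{sec:key} descends from the proofs by Haagerup~\cite{Haagerup} and Ozawa~\cite{Oz12} that $\Z^2\rtimes\SL_2(\Z)$ is not weakly amenable. The ping-pong sets are those familiar from relative property (T)~\cite{Shalom,Kassabov}, and the groups are of the kind used by de Cornulier~\cite{Cor}. The final counting argument follows the pattern of~\cite{Oz04}.

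Sections~\ref{sec:approx} and~\ref{sec:center} are independent of each other. For Theorem~\ref{thm:sl} alone, one may take $N=\mathbb C$ and $\cR=\Z$ throughout and omit Subsection~\ref{sec:family}.

\section{Preliminaries}

\subsection{Notation and standard results}

A \emph{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$. We write $\|\cdot\|_p$ for the associated $L_p$-norms and $E_B$ for the trace-preserving expectation onto a subalgebra $B$. We fix a free ultrafilter $\omega$ on $\mathbb N$. The symbol $o(1)$ refers to the limit along $\omega$, and $\prod_\omega N_k$ is the tracial ultraproduct. For finite-dimensional unital subalgebras $B_k\subset N_k$, the relative commutant of $\prod_\omega B_k$ is $\prod_\omega(B_k'\cap N_k)$. Group elements are identified with the corresponding unitaries, and $F_2$ is the free group of rank two.

A tracial algebra with separable predual is QWEP if and only if it has a trace-preserving embedding into an ultraproduct of matrix algebras~\cite{Kirchberg}. QWEP passes to opposite algebras, direct products, corners, ranges of conditional expectations, tensor products with type I algebras, and crossed products by amenable groups~\cite{OzQ}.

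For normal positive functionals, with square roots taken in the standard form, the Powers--St\o rmer inequality reads
\begin{equation}\label{eq:PS}
\|\varphi^{1/2}-\psi^{1/2}\|^2\le\|\varphi-\psi\|.
\end{equation}
For positive $a,b$ in the $L_2$-space of a semifinite trace, \cite[Lemma~1.2.6]{Connes} gives
\begin{equation}\label{eq:connes}
\int_0^\infty\|1_{(t,\infty)}(a^2)-1_{(t,\infty)}(b^2)\|_2^2\,dt\le\|a-b\|_2\|a+b\|_2 .
\end{equation}
For matrices, $\||a|-|b|\|_2\le\sqrt2\|a-b\|_2$ by~\cite{AY}.

Let $W$ be a semifinite von Neumann algebra. For $Y=(Y_{ij})\in\M_l(W)$, put $Y^t=(Y_{ji})$, $\Tr Y=\sum_iY_{ii}\in W$, and
\[
[Y]=\max\bigl\{\|Y\|,\ \|Y^t\|,\ \|\Tr(Y^*Y)\|^{1/2},\ \|\Tr(YY^*)\|^{1/2}\bigr\}.
\]
The letters $\epsilon_i,\epsilon_j'$ denote independent random signs. We need the dual form of the noncommutative Khintchine inequality in $L_1$ for chaos of order two.

\begin{theorem}[{Haagerup and Pisier \cite[Section~3]{HP}}]\label{thm:HP}
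There is an absolute constant $K_0$ with the following property. For each $Y\in\M_l(W)$ there is a function $\widetilde Y:\{\pm1\}^l\times\{\pm1\}^l\to W$ such that $\E(\epsilon_i\epsilon_j'\widetilde Y)=Y_{ij}$ for all $i,j$, and $\max\|\widetilde Y\|\le K_0[Y]$.
\end{theorem}

A \emph{partition of unity} is a finite family of projections with sum $1$.

\begin{theorem}[de la Salle \cite{dlS}]\label{thm:dlS}
Let $a_j$ be finitely many positive elements of a tracial algebra, with $\sum a_j=1$ and $\sum\tau(a_j^2)>1-\eps$. Then there is a partition of unity $(p_j)$ with $\sum\|p_j-a_j\|_2^2<9\eps$.
\end{theorem}

\subsection{A Kazhdan group with a large center}\label{sec:groups}

Let $\cR$ be either $\Z$ or a nonzero finitely generated unital algebra over the field $\mathbb F_2$. The group $\EL_n(\cR)$ is generated by the elementary matrices $e_{ij}(r)$. Using blocks of sizes $1,3,2$, define
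\[
\Lambda(\cR)=\left\{\begin{pmatrix}1&b&a\\0&h&c\\0&0&k\end{pmatrix}:\ h\in\EL_3(\cR),\ k\in\EL_2(\cR)\right\}\subset\EL_6(\cR).
\]
Let $\Delta$ be the normal subgroup given by $k=1$. Let $A\cong\cR^2$ consist of those elements of $\Delta$ with $h=1$, $b=0$ and $c=0$. Then $A$ is central in $\Delta$ and normal in $\Lambda(\cR)$, which acts on it by $a\mapsto ak^{-1}$.

The group $\Delta$ has property (T). Indeed, $\EL_3(\cR)\ltimes\cR^3$ has property (T), for rows as well as columns, by~\cite{EJ,Kassabov}. Three such subgroups boundedly generate $\Delta$, because $e_{1j}(r)=[e_{12}(r),e_{2j}(1)]$ for $j=5,6$.

Let $X=\widehat A=\widehat{\cR}^{\,2}$ be the dual group. We write it additively and give it a translation invariant metric $d$, with open balls $U(x,\rho)$. The action of $\Lambda(\cR)$ on $X$ is normalized so that the spectral projections of $A$ satisfy $g1_Pg^{-1}=1_{gP}$. With $(r\chi)(a)=\chi(ar)$, the element $e_{56}(r)$ acts by $(\chi_1,\chi_2)\mapsto(\chi_1\pm r\chi_2,\chi_2)$, with a fixed sign. The element $e_{65}(r)$ acts symmetrically.

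An \emph{$\eps$-system} consists of finite sets $H,H'\subset\Lambda(\cR)$ and open sets $D,D'\subset X$ such that $D\cup D'\cup\{0\}$ is a neighborhood of $0$,
\[
1\in H,\qquad |H|\ge2,\qquad |H^2|\le2|H|,\qquad
|\{c\in H:c^{-1}x\in D\}|\le\eps|H|\quad(x\in X),
\]
and the same four conditions hold for $H'$ and $D'$.

\begin{lemma}\label{lem:system}
Let $K\ge2$.
\begin{enumerate}
\item For $\cR=\Z$, the sets $H=\{e_{56}(j):0\le j<K\}$ and $H'=\{e_{65}(j):0\le j<K\}$ belong to a $4/K$-system.
\item For an $\mathbb F_2$-algebra $\cR$, let $\cR^{(K)}$ be the span of the words of length at most $K$ in a fixed finite generating set. Then $H=e_{56}(\cR^{(K)})$ and $H'=e_{65}(\cR^{(K)})$ belong to a $2^{-K}$-system.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $D'$ is obtained from $D$ by exchanging the coordinates.

(1) Let $D$ be the image in $\mathbb R^2/\Z^2$ of the set $\{|x_1|<2|x_2|<1/(4K)\}$. If $(x_1+jx_2,x_2)$ and $(x_1+j'x_2,x_2)$ both lie in $D$ and $|j-j'|<K$, then $|j-j'|<4$.

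(2) Put $\nu(\chi)=\inf\{n:\chi|_{\cR^{(n)}}\ne0\}$ and
\[
D=\{(\chi_1,\chi_2):K\le\nu(\chi_2)<\infty,\ \nu(\chi_1)\ge\nu(\chi_2)\}.
\]
Suppose that $n=\nu(\chi_2)$ is finite and $n\ge K$. The set of $r\in\cR^{(K)}$ with $\nu(\chi_1+r\chi_2)\ge n$ is either empty or a coset of the subspace $V=\{r\in\cR^{(K)}:\nu(r\chi_2)\ge n\}$. Take a word of length $n$ on which $\chi_2$ is nonzero, and let $w_l$ be its suffix of length $l$. Then $\nu(w_l\chi_2)=n-l$. Hence $w_1,\dots,w_K$ are linearly independent modulo $V$, and $V$ has index at least $2^K$.
\end{proof}

\section{From a complemented embedding to approximate representations}\label{sec:approx}

In this section $\Lambda$ is any countable group, $M=L(\Lambda)$, and $N$ is a tracial algebra with separable predual. Put
\[
\widetilde N=N\oplus N^{\op},\qquad \cN=\widetilde N\vt B(\ell_2)\vt L_\infty(0,\infty),
\]
and give $\cN$ the product trace.

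\begin{proposition}\label{prop:approx}
Suppose that $L(\Lambda\times F_2)\cemb N\vt B(\cH)$. Then there is $\lambda<\infty$ with the following property. For each finite $F\subset\Lambda$ and each $\eps>0$, there are a projection $p\in\cN$ of trace one, unitaries $\pi(g)\in p\cN p$ for $g\in\Lambda$, and a linear map $u:M\to p\cN p$ with $\|u\|\le\lambda$, such that for $g,h\in F$:
\begin{enumerate}
\item $\|\pi(gh)-\pi(g)\pi(h)\|_2<\eps$;
\item $\Rea\tau(\pi(g)^*u(g))>1-\eps$;
\item $|\tau(\pi(g))|<\eps$ if $g$ has an infinite conjugacy class.
\end{enumerate}
If $N=\mathbb C$, then $u$ can be taken normal and of finite rank.
\end{proposition}

By an \emph{amplification} we mean an algebra $\widetilde N\vt B(\cK)$ with $\cK$ infinite-dimensional. A direct product of amplifications is the range of a conditional expectation on a single amplification.

\subsection{Making the projection completely positive}

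\begin{lemma}\label{lem:cb}
Under the hypothesis of Proposition~\ref{prop:approx}, there are an amplification $W$, a bounded map $u:M\to W$ and a completely bounded map $v:W\to M$ with $vu=\id_M$.
\end{lemma}

\begin{proof}
Put $W_0=N\vt B(\cH)$, where we may assume $\dim\cH=\infty$. The factor $L(F_2)$ contains every $\M_m$. Hence there are maps $u_m:\M_m(M)\to W_0$ and $v_m:W_0\to\M_m(M)$ with $v_mu_m=\id$, $\|u_m\|\le1$ and $\|v_m\|\le\lambda_0$, where $\lambda_0$ does not depend on $m$. Define $C:M\to\M_m(W_0)$ and $V:\M_m(W_0)\to M$ by
\[
C(x)=\frac1m\sum_{i,j}e_{ij}\otimes u_m(e_{ij}\otimes x),\qquad
V(Y)=\frac1m\sum_{i,j}v_m(Y_{ij})_{ij}.
\]
Then $VC=\id_M$. Averaging over a Haar distributed unitary $a\in\M_m$ gives
\begin{gather*}
C(x)=\E\,\bar a\otimes u_m(a\otimes x),\qquad C(x)^t=\E\,a^*\otimes u_m(a\otimes x),\\
\Tr(C(x)^*C(x))=\tfrac1m\,\E\,u_m(a\otimes x)^*u_m(a\otimes x),
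\end{gather*}
and a similar formula for $\Tr(C(x)C(x)^*)$. Thus, for a contraction $x$, both $C(x)$ and $C(x)^t$ are contractions, and these two partial traces are at most $1/m$.

We need two estimates. The first is
\begin{equation}\label{eq:V}
\|(\id_r\otimes V)(Y)\|\le K_0\lambda_0[Y]\qquad(Y\in\M_{rm}(W_0)).
\end{equation}
To see it, take $\widetilde Y$ from Theorem~\ref{thm:HP}, and form the $r\times m$ matrices $\alpha=m^{-1/2}(\epsilon_{ai})$ and $\beta=m^{-1/2}(\epsilon'_{bj})$. Then $(\id_r\otimes V)(Y)=\E\,\alpha\,v_m(\widetilde Y)\beta^*$ and $\E\alpha\alpha^*=\E\beta\beta^*=1$. The Cauchy--Schwarz inequality gives \eqref{eq:V}.

The second estimate concerns a projection $P\in\M_l(W_0)$ with $\Tr P\le\vartheta$. For a contraction $Z$, the matrix $Y=PZP$ satisfies
\begin{equation}\label{eq:thin}
\Tr(Y^*Y)\le\vartheta,\qquad\Tr(YY^*)\le\vartheta,\qquad\|Y^t\|\le\vartheta .
\end{equation}
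Only the last bound needs proof. With $G=ZP$, we have
\[
\Bigl|\sum_{i,j}\langle Y_{ij}\xi_i,\eta_j\rangle\Bigr|
=\Bigl|\sum_{i,j,s}\langle G_{sj}\xi_i,P_{si}\eta_j\rangle\Bigr|
\le\|\Tr(G^*G)\|^{1/2}\|\Tr P\|^{1/2}\|\xi\|\|\eta\|.
\]

Fix a finite set $F$ of contractions in $M$, a number $\delta>0$ and an integer $r$. Let $P$ be the spectral projection of $\sum_{x\in F}(C(x)^*C(x)+C(x)C(x)^*)$ for the interval $(\delta^2,\infty)$. Define $P'$ in the same way from the matrices $C(x)^t$. Then $\Tr P$ and $\Tr P'$ are at most $2|F|/(\delta^2m)$, and for $x\in F$,
\[
\|C(x)-PC(x)P\|\le2\delta,\qquad\|C(x)^t-P'C(x)^tP'\|\le2\delta .
\]
Let $W_1=\M_m(W_0)\oplus\M_m(W_0)^{\op}$, which is an amplification. Define
\[
u_*(x)=(C(x),C(x)^t),\qquad v_*(Z,Z')=V\bigl(PZP+(P'Z'P')^t\bigr).
\]
Take $m$ large. Applying \eqref{eq:thin} to $1_r\otimes P$ and $1_r\otimes P'$, and then \eqref{eq:V}, we get $\|\id_r\otimes v_*\|\le2K_0\lambda_0$. For the second summand we use $[Y]=[Y^t]$, and the fact that the norm of $(Z'_{ab})$ over the opposite algebra is the ordinary norm of $(Z'_{ba})$. Also by \eqref{eq:thin},
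\[
\bigl[C(x)-PC(x)P-(P'C(x)^tP')^t\bigr]\le3\delta\qquad(x\in F),
\]
so $\|x-v_*u_*(x)\|\le3K_0\lambda_0\delta$. Finally, take the direct product of the algebras $W_1$ over all triples $(F,\delta,r)$. Let $u$ have the coordinates $u_*$, and let $v$ be the weak$^*$ limit of the maps $v_*$ along an ultrafilter refining the natural order on the triples.
\end{proof}

\begin{lemma}\label{lem:cp}
In Lemma~\ref{lem:cb}, the map $v$ can be taken completely positive.
\end{lemma}

\begin{proof}
For tuples $\mathbf g,\mathbf h\in\Lambda^r$, define maps between $M$ and $\M_r(W)$ by
\[
u_{\mathbf g,\mathbf h}(x)=\frac1r\bigl(u(g_ixh_j^{-1})\bigr)_{i,j},\qquad
v_{\mathbf g,\mathbf h}(Z)=\frac1r\sum_{i,j}g_i^{-1}v(Z_{ij})h_j .
\]
Then $v_{\mathbf g,\mathbf h}u_{\mathbf g,\mathbf h}=\id$, $\|u_{\mathbf g,\mathbf h}\|\le\|u\|$ and $\|v_{\mathbf g,\mathbf h}\|\le\|v\|_{cb}$. Let $c$ be the supremum of $\|\tau\circ v_{\mathbf g,\mathbf h}\|$ over all $r,\mathbf g,\mathbf h$. By the Russo--Dye theorem, we can choose a sequence of such pairs of maps $(u_l,v_l)$ and unitaries $w_l\in\M_{r_l}(W)$ with $\tau(v_l(w_l))\to c$. Using the algebra $W'=\prod_l\M_{r_l}(W)$, put
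\[
u'(x)=(w_l^*u_l(x))_l,\qquad v'((Z_l)_l)=\text{w}^*\text{-}\lim_{l\to\omega}v_l(w_lZ_l).
\]
Then $v'u'=\id$.

For $\mathbf k\in\Lambda^s$, the functional $\tau\circ v'_{\mathbf k,\mathbf k}$ on $\M_s(W')$ has norm at most $c$. This follows from the definition of $c$, applied to the product tuples $(g_ik_a)_{i,a}$ and $(h_jk_b)_{j,b}$. Its value at $1$ is $\tau(v'(1))=c$, so it is positive. Therefore $\sum_{a,b}\langle v'(z_a^*z_b)k_b,k_a\rangle\ge0$ in $L_2(M)$, for all $z_a\in W'$ and $k_a\in\Lambda$. Since $\Lambda$ spans a dense subspace of $L_2(M)$, the map $v'$ is completely positive.
\end{proof}

\subsection{An invariant vector}

Let $u,v$ be as in Lemma~\ref{lem:cp}. Let $\sigma$ be the Stinespring representation of $v:W\to M\subset B(L_2(M))$, acting on the completion $\cK$ of $W\otimes L_2(M)$. Right multiplication on $L_2(M)$ induces a normal right action of $M$ on $\cK$ which commutes with $\sigma$. The vector $\xi=1\otimes1$ satisfies
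\begin{equation}\label{eq:one}
\langle\sigma(u(g))\xi,\xi g\rangle=1\qquad(g\in\Lambda).
\end{equation}
For $\eta\in\cK$, let $\varphi_\eta$ be its vector functional on the commutant $\sigma(W)'$. Call $\zeta$ \emph{balanced} if $\varphi_{\zeta g}=\varphi_\zeta$ for all $g\in\Lambda$.

In that case, $y\zeta\mapsto y(\zeta g)$ for $y\in\sigma(W)'$ defines a unitary on the closure of $\sigma(W)'\zeta$, and it extends to a unitary in $\sigma(W)''$. By Kaplansky's density theorem,
\begin{equation}\label{eq:kap}
\zeta g\in\overline{\{\sigma(t)\zeta:\ t\in W\text{ unitary}\}}\qquad(\zeta\text{ balanced},\ g\in\Lambda).
\end{equation}

\begin{lemma}\label{lem:balanced}
There are a balanced unit vector $\zeta$ and a bounded map $u':M\to W$ such that $\Rea\langle\sigma(u'(g))\zeta,\zeta g\rangle\ge1$ for every $g\in\Lambda$.
\end{lemma}

\begin{proof}
Choose isometries $s_n\in W$ with orthogonal ranges. If $\zeta_1$ and $\zeta_2$ are balanced, then so is $\sigma(s_1)\zeta_1+\sigma(s_2)\zeta_2$. Thus the vectors $\sigma(z)\zeta$, with $z\in W$ and $\zeta$ balanced, form a linear subspace. Its closure $\cK_0$ reduces both $\sigma$ and the right action. Write $\xi=\xi_0+\xi_1$ with $\xi_0\in\cK_0$ and $\xi_1\perp\cK_0$.

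Consider the closed convex hull of the vectors $\varphi_{\xi_1g}^{1/2}$, $g\in\Lambda$, in the standard form of $\sigma(W)'$. Its element of least norm is $\psi^{1/2}$, where $\psi$ is a $\Lambda$-invariant normal positive functional that vanishes on the projection onto $\cK_0$. Write $\psi=\sum_n\varphi_{\eta_n}$ with $\eta_n\perp\cK_0$. The vector $\sum\sigma(s_n)\eta_n$ is balanced and orthogonal to $\cK_0$, so $\psi=0$. Hence $\|\sum_f\nu(f)\varphi_{\xi_1f}^{1/2}\|$ can be made arbitrarily small by choosing a suitable finitely supported probability measure $\nu$ on $\Lambda$.

For $\eta,\eta'\in\cK$, let $q\in\sigma(W)'$ be the support of $(\varphi_\eta-\varphi_{\eta'})_+$. Inequality \eqref{eq:PS} rearranges to $\|(1-q)\eta\|^2+\|q\eta'\|^2\le\langle\varphi_\eta^{1/2},\varphi_{\eta'}^{1/2}\rangle$. Consequently,
\[
|\langle\sigma(z)\eta,\eta'\rangle|\le\|z\|\,(\|\eta\|+\|\eta'\|)\,\langle\varphi_\eta^{1/2},\varphi_{\eta'}^{1/2}\rangle^{1/2}\qquad(z\in W).
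\]
Apply this with $z=u(fg)$, $\eta=\xi_1g^{-1}$ and $\eta'=\xi_1f$, and average over $f$. For a suitable $\nu$ we obtain $\sum_f\nu(f)|\langle\sigma(u(fg))\xi_1,\xi_1fg\rangle|\le1/4$, uniformly in $g$.

Now use \eqref{eq:one}, and approximate $\xi_0$ by $\sigma(z)\zeta$ with $\zeta$ a balanced unit vector. This gives
\[
\Rea\sum_f\nu(f)\langle\sigma(z^*u(fg)z)\zeta,\zeta fg\rangle\ge\tfrac12\qquad(g\in\Lambda).
\]
By \eqref{eq:kap}, choose unitaries $t_f$ with $\sigma(t_f)\zeta$ close enough to $\zeta f$. The map $u'(x)=4\sum_f\nu(f)t_f^*z^*u(fx)z$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Let $\lambda=\|u'\|$, and let $\phi=\langle\sigma(\cdot)\zeta,\zeta\rangle$, a state on $W$. The function $g\mapsto\langle\zeta g,\zeta\rangle$ is a class function because $\zeta$ is balanced. It vanishes at infinity because the right action is normal. So it vanishes on infinite conjugacy classes.

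Given $\delta>0$, choose unitaries $t_g\in W$ with $\|\sigma(t_g)\zeta-\zeta g\|<\delta$. Then $\|\phi(t_g^*\,\cdot\,t_g)-\phi\|\le2\delta$, and
\begin{equation}\label{eq:phi}
|\phi(t_{gh}^*t_gt_h)-1|<3\delta,\qquad|\phi(t_g)-\langle\zeta g,\zeta\rangle|<\delta,\qquad\Rea\phi(t_g^*u'(g))>1-2\lambda\delta .
\end{equation}
Consider the normal states on $W$ that satisfy \eqref{eq:phi} for $g,h\in F$ and whose density $\varrho$ lies in some corner $\M_n(\widetilde N)$. They form a convex set with $\phi$ in its weak$^*$ closure. By the Hahn--Banach theorem, one of them also satisfies $\|t_g\varrho t_g^*-\varrho\|_1<3\delta$ for all $g\in F\cup F^2$.

Put $p=(1_{(s,\infty)}(\varrho))_{s>0}\in W\vt L_\infty(0,\infty)$. We may regard $p$ as a projection of $\cN$. For $b\in W$ we have $\tau(pbp)=\tau(\varrho b)$. By \eqref{eq:PS} and \eqref{eq:connes}, $\|[t_g,p]\|_2^2\le2\sqrt{3\delta}$ for $g\in F\cup F^2$. Hence $pt_gp$ is within $O(\delta^{1/4})$, in $\|\cdot\|_2$, of a unitary $\pi(g)\in p\cN p$. Put $u(x)=pu'(x)p$. For small $\delta$, conditions (1)--(3) follow from \eqref{eq:phi}.

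If $N=\mathbb C$, then $u$ has finite-dimensional range $E$. The space of bounded maps $M\to E$ is the bidual of the space of normal ones. By Goldstine's theorem, we may replace $u$ by a normal map of norm at most $\lambda$ that still satisfies (2).
\end{proof}

\section{The commutant of a Kazhdan group in a matrix ultraproduct}\label{sec:center}

Throughout this section, the $N_k$ are matrix algebras, $\cM=\prod_\omega N_k$, $\Delta$ is a countable group with property (T), and $\pi$ is a homomorphism from $\Delta$ to the unitary group of $\cM$. Put $\cD=\pi(\Delta)'\cap\cM$.

\begin{theorem}\label{thm:center}
There are unital abelian subalgebras $Z_k\subset N_k$ such that the center of $\cD$ is $\prod_\omega Z_k$.
\end{theorem}

We usually suppress the index $k$. Fix a finite Kazhdan set $S\subset\Delta$ and unitary lifts $u_s$ of $\pi(s)$. Both in $N_k$ and in $\cM$, put
\[
\cE(x)=\frac1{|S|}\sum_{s\in S}\|[u_s,x]\|_2^2 .
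\]
Property (T), applied to the conjugation action on $L_2(\cM)$, gives $\kappa\in(0,1)$ with
\begin{equation}\label{eq:gap}
\kappa\|x-E_\cD x\|_2^2\le\cE(x)\qquad(x\in\cM).
\end{equation}
Let $\Phi(x)=\frac x2+\frac1{4|S|}\sum_s(u_sxu_s^*+u_s^*xu_s)$. This map is unital, positive and trace-preserving. On $L_2(\cM)$ we have $0\le\Phi\le1$ and $\|\Phi^n-E_\cD\|\le(1-\kappa/4)^n$. Let $n=n_k$ tend to infinity slowly enough along $\omega$, and put $\Psi=\Phi^{n}$. Then there are numbers $\theta=\theta_k\in(0,1]$ with $\theta=o(1)$ such that, for $\omega$-almost all $k$ and all contractions $x\in N_k$,
\begin{equation}\label{eq:psi}
\cE(\Psi x)\le\theta^{32},\qquad\kappa\|\Psi x-x\|_2^2\le\cE(x)+\theta^{32}.
\end{equation}
Taking $x=\sum\epsilon_jb_j$ and averaging over the signs, we obtain, whenever $b_j\ge0$ and $\sum b_j\le1$,
\begin{equation}\label{eq:psifam}
\sum_j\cE(\Psi b_j)\le\theta^{32},\qquad\kappa\sum_j\|\Psi b_j-b_j\|_2^2\le\sum_j\cE(b_j)+\theta^{32}.
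\end{equation}

\subsection{A maximal abelian subalgebra}

We first show that a regularized Gram--Schmidt process is Lipschitz, with a constant independent of the number of steps.

\begin{lemma}\label{lem:GS}
Let $r_1,\dots,r_m$ be projections in a matrix algebra, and let $\gamma>0$. Put $\Sigma_j=r_1+\dots+r_j$ and $g_j=\gamma(\gamma+\Sigma_j)^{-1}$ for $0\le j\le m$. Put $a_j=g_{j-1}-g_j$ for $1\le j\le m$, and $a_{m+1}=g_m$. Then $a_j\ge0$, $\sum a_j=1$, and for every unitary $u$,
\[
\sum_{j\le m+1}\|[u,a_j]\|_2^2\le\frac4\gamma\sum_{j\le m}\|[u,r_j]\|_2^2 .
\]
For $j\le m$, the matrices $a_j$ and $r_j$ have the same rank, and $\tau(a_j\Sigma_{j-1})\le\gamma\tau(r_j)$.
\end{lemma}

\begin{proof}
For $j\le m$ we have $0\le a_j\le g_{j-1}$ and $a_j=\gamma^{-1}g_{j-1}r_jg_j$. So $g_{j-1}^{-1/2}a_jg_{j-1}^{-1/2}$ is a positive contraction of the same rank as $r_j$. Since $\Sigma_{j-1}\le\gamma g_{j-1}^{-1}$, the last assertions follow.

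Let $T$ be the $(m+1)\times m$ block matrix whose first row is $(r_1,\dots,r_m)$, with $\sqrt\gamma\,1_m$ below it. Let $P_j$ be the projection onto the span of its first $j$ block columns. Put $P_{m+1}=1$ and $Q_j=P_j-P_{j-1}$. For $j\le m$, the upper left block of $P_j$ is $\Sigma_j(\gamma+\Sigma_j)^{-1}=1-g_j$. Thus the upper left block of $Q_j$ is $a_j$ for all $j\le m+1$.

Define $T'$ and $Q_j'$ in the same way from the projections $ur_ju^*$. The left inverse $J=(T'^*T')^{-1}T'^*$ of $T'$ has norm at most $\gamma^{-1/2}$. For $i>j$ we have $Q_j'=T'JQ_j'$. Moreover $Q_iTJQ_j'=0$, since $JQ_j'$ has zero block rows beyond the $j$th. So $Q_iQ_j'=Q_i(T'-T)JQ_j'$. Using the trace $\Tr\otimes\tau$, we get
\[
\sum_{i>j}\|Q_iQ_j'\|_2^2\le\gamma^{-1}\|T'-T\|_2^2 .
\]
The same bound holds for $i<j$ by symmetry. Finally, $\sum_j\|Q_j-Q_j'\|_2^2=2\sum_{i\ne j}\|Q_iQ_j'\|_2^2$.
\end{proof}

\begin{lemma}\label{lem:masa}
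There are unital abelian subalgebras $B_k\subset N_k$ such that $\cB=\prod_\omega B_k$ is a maximal abelian subalgebra of $\cD$.
\end{lemma}

\begin{proof}
We choose projections $r_1,r_2,\dots$ in $N_k$ successively, and use the notation of Lemma~\ref{lem:GS} with $\gamma=\theta^4$. Call a nonzero projection $q$ \emph{admissible at step $j$} if
\[
\cE(q)\le\theta^8\tau(q)\qquad\text{and}\qquad\tau(q\Sigma_{j-1})\le\theta\tau(q).
\]
Let $r_j$ be an admissible projection of least rank, if there is one. Expanding the square gives $\tau(\Sigma_j)^2\le\tau(\Sigma_j^2)\le(1+2\theta)\tau(\Sigma_j)$. So the process stops after some number $m$ of steps, with $\tau(\Sigma_m)\le1+2\theta$ and $\|\Sigma_m\|_2\le3$. Lemma~\ref{lem:GS}, together with $\tau(g_m\Sigma_m)\le\gamma$, yields
\begin{equation}\label{eq:aj}
\sum_{j\le m+1}\cE(a_j)\le12\theta^4,\qquad\sum_{j\le m+1}\tau(a_j\Sigma_{j-1})\le4\theta^4 .
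\end{equation}

Put $\rho_j=\tau(r_j)$ for $j\le m$, and $\rho_{m+1}=\infty$. Every projection $q$ satisfies
\[
\tau(q)-\tau(q)^2/\rho_j\le\theta^{-8}\cE(q)+\theta^{-1}\tau(q\Sigma_{j-1}).
\]
Indeed, the left side is nonpositive if $q$ is admissible at step $j$, and otherwise the right side is at least $\tau(q)$. For $c\ge0$, apply this to $q_t=1_{(t,\infty)}(c)$ and integrate against $2t\,dt$. We have $\int2tq_t\,dt=c^2$ and $\int2t\tau(q_t)^2dt\le\tau(c)^2$. Using \eqref{eq:connes} for the term with $\cE$, we obtain
\begin{equation}\label{eq:nash}
\tau(c^2)-\tau(c)^2/\rho_j\le2\theta^{-8}\cE(c)^{1/2}\|c\|_2+\theta^{-1}\tau(c^2\Sigma_{j-1}).
\end{equation}

Let $0\le x\le1$ satisfy $\cE(x)\le\theta^{32}$. Put $b_j=a_jxa_j$ and $c_j=\Psi b_j$. Then $b_j^2\le b_j\le a_j$, and the Leibniz rule and \eqref{eq:aj} give $\sum\cE(b_j)=O(\theta^4)$. The matrix $w=\sum(c_j-b_j)^2$ satisfies $w\le4$, and $\tau(w)=O(\theta^4)$ by \eqref{eq:psifam}. Hence
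\[
\sum_j\tau(c_j^2\Sigma_{j-1})\le2\sum_j\tau(a_j\Sigma_{j-1})+2\|w\|_2\|\Sigma_m\|_2=O(\theta^2).
\]
Also $\sum\cE(c_j)^{1/2}\|c_j\|_2\le\theta^{16}$ by \eqref{eq:psifam}. Now sum \eqref{eq:nash} over $j$ with $c=c_j$. Since $\tau(c_j)=\tau(b_j)$ and $\sum\tau(c_j^2)=\sum\tau(b_j^2)+o(1)$, we get
\begin{equation}\label{eq:flat}
\sum_{j\le m+1}\|b_j-\beta_je_j\|_2^2=\sum_{j\le m+1}\bigl(\tau(b_j^2)-\tau(b_j)^2/\rho_j\bigr)=o(1).
\end{equation}
Here $\beta_j=\tau(b_j)/\rho_j\in[0,1]$, the projection $e_j$ is the support of $a_j$ for $j\le m$, and $e_{m+1}=0$.

Taking $x=1$ in \eqref{eq:flat} shows that $\tau(a_{m+1})=o(1)$. Therefore $\sum_{j\le m}\tau(e_j-a_j)\le2\theta+\tau(a_{m+1})=o(1)$. It follows that $\sum\|e_j-a_j\|_2^2=o(1)$ and $\sum\tau(a_j^2)=1-o(1)$. Theorem~\ref{thm:dlS} provides a partition of unity $(p_j)$ with $\sum\|p_j-a_j\|_2^2=o(1)$. Let $B_k$ be its linear span.

By \eqref{eq:aj}, $\sum\cE(p_j)=o(1)$. This says that $\|u_s-\sum p_ju_sp_j\|_2=o(1)$, so $\cB\subset\cD$. Now let $x\in\cB'\cap\cD$ with $0\le x\le1$. By \eqref{eq:psi}, $x$ has lifts between $0$ and $1$ with $\cE(x)\le\theta^{32}$. Then \eqref{eq:flat} gives $\|\sum p_jxp_j-\sum\beta_jp_j\|_2=o(1)$. Thus $x\in\cB$.
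\end{proof}

\subsection{The center}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
Let $(p_j)$ be the minimal projections of $B_k$, and write $p_J=\sum_{j\in J}p_j$. Since $\pi(S)\subset\cB'$, we may choose the lifts $u_s$ to commute with $B_k$. Then $\cE(x)=\sum_{i,j}\cE(p_ixp_j)$, and $\Phi$ preserves each block $p_iN_kp_j$. Write $i\sim j$ if there is a contraction $v\in p_iN_kp_j$ with
\[
\|v\|_2^2\ge\tfrac12\max\{\tau(p_i),\tau(p_j)\},\qquad\cE(v)\le\tfrac\kappa2\|v\|_2^2 .
\]
This relation is reflexive and symmetric. We prove two claims.

\emph{Claim 1. If $x\in\cD$, then $\sum_{i\not\sim j}\|p_ixp_j\|_2^2=o(1)$.}

Take contractive lifts, and put $x_{ij}=p_ixp_j$. For $y\in\cB'$ we have $E_\cD y\in\cB'\cap\cD=\cB$. So \eqref{eq:gap} gives $\kappa\|y-E_{B_k}y\|_2^2\le\cE(y)+o(1)$, uniformly over the contractions $y\in B_k'$.

Consider $y=\sum_{i,j}\epsilon_{ij}|x_{ij}|\in B_k'$, with independent signs. We have $\E\,\cE(y)\le2\cE(x)=o(1)$ by \cite{AY}. Also $\E\,\tau(y^4)\le3$, because $\sum|x_{ij}|^2\le1$. Truncating $y$ at levels $\pm t$ does not increase $\cE$, and it changes $y$ by at most $\tau(y^4)^{1/2}/t$ in $\|\cdot\|_2$. Since $t$ is arbitrary, we conclude that
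\[
\sum_{i,j}\operatorname{dist}_2(|x_{ij}|,\mathbb Cp_j)^2=\E\,\|y-E_{B_k}y\|_2^2=o(1).
\]
The same holds for $|x_{ij}^*|$ and $p_i$.

Fix a small $\delta>0$, and discard a set of pairs with $\sum\|x_{ij}\|_2^2=o(1)$. For each remaining pair, we may assume that $x_{ij}\ne0$ and that the three numbers $\cE(x_{ij})^{1/2}$, $\operatorname{dist}_2(|x_{ij}|,\mathbb Cp_j)$ and $\operatorname{dist}_2(|x_{ij}^*|,\mathbb Cp_i)$ are at most $\delta\|x_{ij}\|_2$. Let $x_{ij}=v|x_{ij}|$ be the polar decomposition, and let $\beta=\tau(|x_{ij}|)/\tau(p_j)$. Then
\[
\|x_{ij}-\beta v\|_2\le\delta\|x_{ij}\|_2,\qquad\beta^2\tau(p_j-v^*v)\le\delta^2\|x_{ij}\|_2^2,\qquad\beta^2\tau(p_j)\ge(1-\delta^2)\|x_{ij}\|_2^2,
\]
and similarly on the left. If $\delta$ is small in terms of $\kappa$, then $v$ shows that $i\sim j$. This proves Claim 1.

\emph{Claim 2. For each $k$, let $f$ be an injective map on a set $J$ of indices, with $f(j)\sim j$. Then there is $V\in\cD$, supported on the blocks $(f(j),j)$, with $V^*V=p_J$ and $VV^*=p_{f(J)}$.}

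Let $v$ be the sum of contractions witnessing $f(j)\sim j$, and let $x=E_\cD v=\lim_n\Phi^nv$. Then $x$ is supported on the blocks $(f(j),j)$, so $x^*x\in\cB'\cap\cD=\cB$. Suppose that $xe=0$ for a projection $e\in\cB$ with $e\le p_J$. We can lift $e$ to projections $p_{J'}$ with $J'\subset J$. Since $E_\cD(ve)=0$, inequality \eqref{eq:gap} gives
\[
\kappa\|ve\|_2^2\le\cE(ve)\le\tfrac\kappa2\|ve\|_2^2 .
\]
Thus $\tau(e)\le2\|ve\|_2^2=0$. So the right support of $x$ is $p_J$, and likewise its left support is $p_{f(J)}$. Take $V$ to be the polar part of $x$. This proves Claim 2.

Choose a maximal family of pairwise disjoint triples $(i,j,l)$ with $i\sim j\sim l$ and $i\not\sim l$. Applying Claim 2 twice gives a partial isometry in $\cD$ supported on the blocks $(i,l)$, whose initial projection is the sum of the $p_l$. It is zero by Claim 1. Related projections have comparable traces, so all indices in these triples have total trace $o(1)$. On the other indices, $\sim$ is an equivalence relation. Let $Z_k$ be spanned by $1$ and the projections $p_J$, where $J$ runs over its classes.

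By Claim 1, $\prod_\omega Z_k$ is central in $\cD$. Conversely, a central projection $e$ of $\cD$ lies in $\cB$, so it lifts to projections $p_J$. In each class, choose a maximal matching between $J$ and its complement. Claim 2 gives $V\in\cD$ implementing these matchings, and $V=(1-e)Ve=0$. So the matched indices have total trace $o(1)$. In each class, the unmatched indices lie either all in $J$ or all outside $J$. Hence $e\in\prod_\omega Z_k$.
\end{proof}

\begin{lemma}\label{lem:perm}
Let $(z_y)$ be the minimal projections of $Z_k$, and let the unitary $w\in\cM$ normalize $\prod_\omega Z_k$. Then there are permutations $y\mapsto wy$ such that $\sum_y\|wz_yw^*-z_{wy}\|_1=o(1)$.
\end{lemma}

\begin{proof}
Put $m(y,y')=\tau(wz_yw^*z_{y'})$, which is a probability distribution on pairs. Testing the hypothesis on $\sum\epsilon_yz_y$ gives $\sum_y\|E_{Z_k}(wz_yw^*)\|_2^2=1-o(1)$. That is, $\sum m(y,y')^2/\tau(z_{y'})=1-o(1)$. Using $w^*$, we get the same with $\tau(z_y)$ in the denominator. So the pairs with $m(y,y')>\frac12\max\{\tau(z_y),\tau(z_{y'})\}$ have probability $1-o(1)$. They form a partial bijection, which we extend to a permutation. Then $\sum\|wz_yw^*-z_{wy}\|_2^2=o(1)$. The supports of these differences have total trace at most $2$, and the Cauchy--Schwarz inequality finishes the proof.
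\end{proof}

\section{The key result for Theorems~\ref{thm:sl} and~\ref{thm:continuum}}\label{sec:key}

Let $\Lambda=\Lambda(\cR)$, with $\Delta$, $A$ and $X$ as in Subsection~\ref{sec:groups}. The von Neumann algebra $\mathcal C=C^*(\Lambda)^{**}$ contains $\Lambda$ and the spectral projections $1_P$ of all Borel sets $P\subset X$. Let $u^1,u^2$ be bounded linear maps from $\mathcal C$ to a tracial algebra. We call them \emph{separated} if, for all $g,g'\in\Lambda$ and $\rho>0$, the sums
\begin{equation}\label{eq:sep}
\sum_{\substack{P,P'\in\cP,\ d(P,0)\ge\rho\\ \diam(P\cup P')\le\delta}}\|u^1(g1_Pg')\|_2\,\|u^2(g1_{P'}g')\|_2
\end{equation}
tend to $0$ as $\delta\to0$, uniformly over the finite Borel partitions $\cP$ of $X$.

\begin{theorem}\label{thm:key}
Let $(H,H',D,D')$ be an $\eps$-system. Let $N_k$ be QWEP tracial algebras with separable preduals, and let $\pi=(\pi_k)$ be a homomorphism from $\Lambda$ to the unitary group of $\prod_\omega N_k$. For each $k$, let $u_k^1,u_k^2:\mathcal C\to N_k$ be separated maps of norm at most $\lambda$. Assume the following.
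\begin{enumerate}
\item[(a)] For each $g\in\Lambda$, $\Rea\tau(\pi_k(g)^*u_k^1(g))\ge1-o(1)$ and $\|u_k^1(g)-u_k^2(g)\|_2=o(1)$.
\item[(b)] Let $\varsigma$ be the spectral measure of $\tau\circ\pi|_A$. For $\varsigma$-almost every $x\in X$, the map $r\mapsto r^{-1}x$ is injective on $H^2$ and on $H'^2$.
\end{enumerate}
Then $32\lambda^2\eps^{1/4}\ge1$.
\end{theorem}

\begin{proof}
\emph{Step 1. Choice of scales.}
Fix $\eps_1>0$. Let $X_\rho$ be the open set of those $x$ for which the closed ball of radius $\rho$ around $x$ has pairwise disjoint images under $r^{-1}$, $r\in H^2$, and also under $r^{-1}$, $r\in H'^2$. By (b), we can fix $\rho$ with $\varsigma(X_\rho)>1-\eps_1$. Since $0$ is a fixed point, $d(x,0)>\rho$ on $X_\rho$. Choose $\delta<\rho/2$ such that $D\cup D'\cup\{0\}$ contains the closure of $U(0,2\delta)$, and $cU(0,\delta)\subset U(0,\rho/2)$ for all $c\in H\cup H'$.

For each $k$, choose $\delta_k>0$ so that the sums \eqref{eq:sep} for $u_k^1,u_k^2$ are less than $1/k$ when the parameters are $\rho/2$ and $\delta_k$, with $g^{-1}\in H$ and $g'\in H'$. By the Lebesgue covering lemma, there is a finite Borel partition $\cP_k$ of mesh less than $1/k$ with the following property. Any two members $P,P'$ contained in a common ball of radius $\delta$ satisfy
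\begin{equation}\label{eq:three}
P-P'\subset D,\qquad\text{or}\qquad P-P'\subset D',\qquad\text{or}\qquad\diam(P\cup P')\le\delta_k .
\end{equation}
Let $\cQ_k$ be the common refinement of the partitions $c\cP_k$, $c\in H\cup H'$. Let $E_k\subset\mathcal C$ be spanned by the first $k$ elements of $\Lambda$ and by the elements $g^{-1}1_Qg'$, where $Q\in\cQ_k$ and $g,g'\in(H\cup H')^2$. From now on we use $u_k^l$ only on the finite-dimensional space $E_k$.

\emph{Step 2. Passage to matrices.}
Embed $N_k$ in an ultraproduct of matrix algebras. A finite-dimensional subspace of a quotient $C^*$-algebra has a linear lifting of norm at most $2$: multiply any linear lifting by $1-e$, with $e$ far out in an approximate unit of the ideal. Lift $u_k^1(E_k)+u_k^2(E_k)$ in this way, and lift each $\pi_k(g)$ to a unitary. A suitable coordinate reproduces any finite set of mixed moments as accurately as we wish.

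We may therefore assume that $N_k$ is a matrix algebra and that $u_k^l:E_k\to N_k$ has norm at most $2\lambda$. The map $\pi$ is still a homomorphism, (a) and (b) still hold, and the sums \eqref{eq:sep} for $\cP_k$ are still less than $1/k$. We drop the index $k$.

\emph{Step 3. The permuted partition.}
Apply Theorem~\ref{thm:center} to $\pi|_\Delta$, and let $(z_y)$ be the minimal projections of $Z_k$. Write $\E_y$ for the average with weights $\tau(z_y)$. Since $\Delta$ is normal, $\pi(\Lambda)$ normalizes $\prod_\omega Z_k$. For each $c\in\Lambda$, Lemma~\ref{lem:perm} gives permutations $y\mapsto cy$ with
\begin{equation}\label{eq:perm}
\sum_y\|\pi(c)z_y\pi(c)^*-z_{cy}\|_1=o(1),\qquad\text{and hence}\qquad\sum_y|\tau(z_y)-\tau(z_{cy})|=o(1).
\end{equation}
Since $A$ is central in $\Delta$, we have $\pi(A)\subset\prod_\omega Z_k$. Unitary lifts in $Z_k$ assign to each $y$ a point of $\mathbb T^A$, and these points are asymptotically multiplicative in probability. By compactness, there are $x_y\in X$ such that $\sum_ya(x_y)z_y$ lifts $\pi(a)$ for each $a\in A$. The law of $x_y$ converges weakly to $\varsigma$, so $x_y\notin X_\rho$ with probability at most $\eps_1+o(1)$. By \eqref{eq:perm} and the identity $\pi(c)\pi(a)\pi(c)^*=\pi(cac^{-1})$, the distance $d(x_{cy},cx_y)$ tends to $0$ in probability.

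For $l=1,2$ and a union $P$ of members of $\cQ_k$, define
\[
m^l_{g,g'}(y,P)=\tau(z_y)^{-1}\,\tau\bigl(u^l(g^{-1}1_Pg')\,\pi(g')^*z_y\pi(g)\bigr).
\]
This is additive in $P$, and $\sum_{Q\in\cQ_k}|m^l_{g,g'}(y,Q)|\le2\lambda$. Let $h\in H$, $h'\in H'$ and $c\in H\cup H'$. We have $(ch)^{-1}1_{cP}(ch')=h^{-1}1_Ph'$. Together with \eqref{eq:perm} and the inequality $\sum_y\|wz_y\|_1\le\|w\|_2$, this gives
\begin{equation}\label{eq:cov}
\E_y\sum_{P\in\cP_k}\bigl|m^l_{h,h'}(y,P)-m^l_{ch,ch'}(cy,cP)\bigr|=o(1).
\end{equation}

\emph{Step 4. A lower bound.}
We claim that for all $h\in H$ and $h'\in H'$,
\begin{equation}\label{eq:lower}
\E_y\sum_{\substack{P,P'\in\cP_k\\P,P'\subset U(x_y,\delta)}}|m^1_{h,h'}(y,P)|\,|m^2_{h,h'}(y,P')|\ge1-o(1).
\end{equation}
Choose a continuous positive definite function $\psi$ on $X$, supported in $U(0,\delta/2)$, with $\psi(0)=1$. Then $\psi(x)=\sum_a\mu(a)a(x)$ for a probability measure $\mu$ on $A$. Pick points $x_P\in P$, and put
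\[
t^l(y)=\sum_{P\in\cP_k}\psi(x_P-x_y)\,m^l_{h,h'}(y,P).
\]
For each $a\in A$, the elements $\sum_Pa(x_P)1_P$ converge to $a$ in norm. So (a) gives
\begin{gather*}
\Rea\E_yt^1(y)=\sum_a\mu(a)\Rea\tau\bigl(u^1(h^{-1}ah')\pi(h^{-1}ah')^*\bigr)+o(1)\ge1-o(1),\\
\E_y|t^1(y)-t^2(y)|\le\sum_a\mu(a)\|(u^1-u^2)(h^{-1}ah')\|_2+o(1)=o(1).
\end{gather*}
Here the sums may be restricted to finite subsets of $A$ that increase slowly with $k$. Since $|t^l|\le2\lambda$, it follows that $\E_y|t^1||t^2|\ge1-o(1)$. This implies \eqref{eq:lower}.

\emph{Step 5. A square function estimate.}
Fix $h'\in H'$ and $y$ with $x_y\in X_\rho$. Let $\cQ(y)$ be the set of those $Q\in\cQ_k$ contained in $U(x_y,\rho)$. With uniform averages over $h,c\in H$, put
\[
a^l_{h,c}(Q)=|m^l_{ch,ch'}(y,Q)|,\qquad f^l(Q)=\bigl(\E_{h,c}\,a^l_{h,c}(Q)^2\bigr)^{1/2}.
\]
We claim that
\begin{equation}\label{eq:square}
\sum_{Q\in\cQ(y)}f^l(Q)\le2\sqrt2\,\lambda .
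\end{equation}
For $r\in H^2$ and $c\in H$, let $F_{rc}=\sum_{Q\in\cQ(y)}F_{rc}(Q)1_Q$, where the scalars satisfy $\sum_{r,c}|F_{rc}(Q)|^2\le1$ for each $Q$. Consider
\[
\xi=\sum_{r,c}\epsilon_r\epsilon'_c\,r^{-1}F_{rc}\,ch'\in E_k,\qquad
\eta=\Bigl(\sum_c\epsilon_c'\pi(ch')^*z_y\Bigr)\Bigl(\sum_r\epsilon_rz_y\pi(r)\Bigr).
\]
The sets $r^{-1}U(x_y,\rho)$ are disjoint, so the row $(r^{-1}1_{U(x_y,\rho)})_{r\in H^2}$ is a contraction. The matrix $(F_{rc})$ is also a contraction. Hence $\|\xi\|\le1$. By the Cauchy--Schwarz inequality, $\E\|\eta\|_1\le(|H||H^2|)^{1/2}\tau(z_y)\le\sqrt2|H|\tau(z_y)$. Averaging $\tau(u^l(\xi)\eta)$ over the signs gives
\[
\Bigl|\sum_{Q\in\cQ(y)}\sum_{r,c}F_{rc}(Q)\,m^l_{r,ch'}(y,Q)\Bigr|\le2\sqrt2\,\lambda|H| .
\]
Optimizing over the $F_{rc}(Q)$ and retaining the pairs $(r,c)=(ch,c)$ proves \eqref{eq:square}.

For given $Q,Q'$, the inclusion $c^{-1}(Q-Q')\subset D$ holds for at most $\eps|H|$ elements $c\in H$. We also have the elementary bound $a^1\le\eps^{-1/4}f^1+\eps^{1/4}(a^1)^2/f^1$, with $0/0=0$. Apply the Cauchy--Schwarz inequality to the first term, and $\sum_{Q'}a^2_{h,c}(Q')\le2\lambda$ to the second. With all sums over $\cQ(y)$, we obtain
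\begin{equation}\label{eq:ping}
\E_{h,c}\!\!\sum_{c^{-1}(Q-Q')\subset D}\!\!a^1_{h,c}(Q)a^2_{h,c}(Q')
\le\eps^{1/4}\sum_{Q,Q'}f^1(Q)f^2(Q')+2\lambda\eps^{1/4}\sum_Qf^1(Q)\le16\lambda^2\eps^{1/4}.
\end{equation}

\emph{Step 6. Conclusion.}
Average \eqref{eq:lower} over $h\in H$ and $h'\in H'$, and split the pairs $(P,P')$ according to \eqref{eq:three}.

Consider first the pairs with $P-P'\subset D$. For each $c\in H$, use \eqref{eq:cov} to replace $m^l_{h,h'}(y,P)$ by $m^l_{ch,ch'}(cy,cP)$. Except with probability $o(1)$, the inclusion $P\subset U(x_y,\delta)$ implies $cP\subset U(x_{cy},\rho)$. Change variables from $y$ to $cy$, which costs $o(1)$ by \eqref{eq:perm}. Then split $cP$ and $cP'$ into members of $\cQ_k$, and average over $c$. The indices with $x_y\notin X_\rho$ contribute at most $4\lambda^2\eps_1+o(1)$. The others contribute at most $16\lambda^2\eps^{1/4}$, by \eqref{eq:ping}.

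The pairs with $P-P'\subset D'$ satisfy the same bound. For them we fix $h$, let $h'$ and $c$ range over $H'$, and use $\xi=\sum\epsilon_c\epsilon'_r(ch)^{-1}F_{cr}r$ with $r\in H'^2$ in Step 5.

It remains to consider the pairs with $\diam(P\cup P')\le\delta_k$. The indices with $x_y\notin X_\rho$ again contribute at most $4\lambda^2\eps_1+o(1)$. For the other indices, $d(P,0)\ge\rho/2$. The function $y\mapsto m^l_{h,h'}(y,P)$ is the conditional expectation of $\pi(h)u^l(h^{-1}1_Ph')\pi(h')^*$ onto $Z_k$. Therefore
\[
\E_y|m^1_{h,h'}(y,P)||m^2_{h,h'}(y,P')|\le\|u^1(h^{-1}1_Ph')\|_2\,\|u^2(h^{-1}1_{P'}h')\|_2 ,
\]
and these pairs contribute less than $1/k$.

Altogether, $1\le32\lambda^2\eps^{1/4}+12\lambda^2\eps_1$. Since $\eps_1$ is arbitrary, the theorem follows.
\end{proof}

\section{The proofs of the main results}

\subsection{The groups \texorpdfstring{$\SL_n(\Z)$}{SL(n,Z)}}

\begin{proof}[Proof of Theorem~\ref{thm:sl}]
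Suppose that $L(\SL_n(\Z))\cemb B(\cH)$, and let $\Lambda=\Lambda(\Z)$. Since $n\ge8$, the group $\SL_n(\Z)$ contains $\Lambda\times\SL_2(\Z)$, and hence $\Lambda\times F_2$. Using the conditional expectation, we get $L(\Lambda\times F_2)\cemb B(\cH)$.

Apply Proposition~\ref{prop:approx} with $N=\mathbb C$, accuracy $1/k$, and finite sets increasing to $\Lambda$. We obtain QWEP tracial algebras $N_k$, a homomorphism $\pi=(\pi_k)$ into their ultraproduct, and normal finite rank maps $u_k:L(\Lambda)\to N_k$ of norm at most $\lambda$. Let $u_k^1=u_k^2$ be the composition of $u_k$ with the quotient map $\mathcal C\to L(\Lambda)$. Then condition (a) of Theorem~\ref{thm:key} holds.

Because $u_k$ is normal and has finite rank, for each $g,g'$ there is $\varphi\in L_1(\mathbb T^2)_+$ with $\|u_k(g1_Pg')\|_2\le\int_P\varphi$ for all $P$. The sum \eqref{eq:sep} is thus at most
\[
\iint_{d(x,x')\le\delta}\varphi(x)\varphi(x')\,dx\,dx',
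\]
which tends to $0$ with $\delta$. So $u_k^1$ and $u_k^2$ are separated.

Every nontrivial element of $A$ has an infinite conjugacy class, so $\varsigma$ is the Haar measure of $\mathbb T^2$. A nontrivial shear fixes only a null set. Hence (b) holds for the systems of Lemma~\ref{lem:system}(1). Theorem~\ref{thm:key} now gives $32\lambda^2(4/K)^{1/4}\ge1$ for every $K\ge2$, which is absurd.
\end{proof}

\subsection{A continuum of groups}\label{sec:family}

For irrational $\alpha\in(0,1)$, let $\Omega_\alpha\subset\{0,1\}^\Z$ be the Sturmian subshift of slope $\alpha$. These subshifts are infinite, minimal and pairwise disjoint. Consider the algebraic crossed products
\[
\cR=C(\{0,1\}^\Z,\mathbb F_2)\rtimes\Z,\qquad\cR_\alpha=C(\Omega_\alpha,\mathbb F_2)\rtimes\Z=\cR/I_\alpha ,
\]
and put $G_\alpha=\EL_8(\cR_\alpha)$. The algebra $\cR$ is generated by the shift $t$, its inverse, and one idempotent. Disjoint subshifts are separated by a clopen set, so
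\begin{equation}\label{eq:comax}
I_\alpha+I_\beta=\cR\qquad(\alpha\ne\beta).
\end{equation}
Comparing highest powers of $t$ shows that, for $0\ne r\in\cR_\alpha$,
\begin{equation}\label{eq:indep}
(t^nr)_{n\ge0}\ \text{ and }\ (rt^n)_{n\ge0}\ \text{ are linearly independent sequences.}
\end{equation}

\begin{lemma}\label{lem:G}
The group $G_\alpha$ has property (T) and contains $\Lambda(\cR_\alpha)\times F_2$. The algebra $L(G_\alpha)$ is a Connes embeddable $\mathrm{II}_1$ factor.
\end{lemma}

\begin{proof}
Property (T) holds by \cite{EJ}. The last two coordinates carry a copy of $\SL_2(\mathbb F_2[t])$, which contains $F_2$ and commutes with $\Lambda(\cR_\alpha)$.

For each $n$, some periodic sequence has the same words of length $n$ as $\Omega_\alpha$. Using a long multiple of its period, we can embed any finite subset of $\cR_\alpha$ in a matrix algebra over $\mathbb F_2$, preserving the sums and products that stay in the subset (compare \cite{GM}). Thus $G_\alpha$ is locally embeddable into finite groups, and $L(G_\alpha)$ is Connes embeddable.

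Suppose that $g\in G_\alpha$ has a finite conjugacy class. Then it commutes with $e_{ij}(r)$ for all $r$ in an additive subgroup of finite index. For such $r$ we get $g_{li}r=0$ when $l\ne i$. By \eqref{eq:indep}, $g$ is diagonal. The same applies to every conjugate of $g$, so $g_{ii}r=rg_{jj}$ for all $r$ and all $i\ne j$. Thus $g$ is a scalar matrix over the center of $\cR_\alpha$. This center is $\mathbb F_2$, because the shift acts freely and minimally on $\Omega_\alpha$. So $g=1$, and $L(G_\alpha)$ is a factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuum}]
We first reduce to a tracial algebra $N$. By Haagerup's reduction theorem \cite[Theorem~2.1]{HJX}, $N$ is the range of a normal conditional expectation on its crossed product by a countable abelian group. That crossed product contains tracial subalgebras $N^{(n)}$, with normal conditional expectations that converge pointwise ultraweakly to the identity. These expectations and a weak$^*$ ultralimit give $N\vt B(\cH)\cemb(\prod_nN^{(n)})\vt B(\cH)$. The algebra $\prod_nN^{(n)}$ is tracial and QWEP, with separable predual. So we may assume that $N$ is tracial.

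Suppose that $L(G_\alpha)\cemb N\vt B(\cH)$ for all $\alpha$ in an uncountable set $\mathcal A$. By Lemma~\ref{lem:G}, Proposition~\ref{prop:approx} applies to each $\Lambda(\cR_\alpha)$ with $\alpha\in\mathcal A$. Shrinking $\mathcal A$, we may assume that one constant $\lambda$ works for all of them. Choose $K\ge2$ with
\begin{equation}\label{eq:K}
32\lambda^22^{-K/4}<1 .
\end{equation}
The set $\cR^{(K)}$ is finite. Shrinking $\mathcal A$ again, we may assume that $I_\alpha\cap\cR^{(K)}$ does not depend on $\alpha\in\mathcal A$. Replace $\cR$ by its quotient by $\bigcap_{\alpha\in\mathcal A}I_\alpha$. Then $\cR^{(K)}$ maps injectively into each $\cR_\alpha$, and \eqref{eq:comax} still holds. Let $\Lambda=\Lambda(\cR)$, and take the $2^{-K}$-system of Lemma~\ref{lem:system}(2).

Let $(\Lambda_k)$ be finite sets containing $1$ and increasing to $\Lambda$. Fix $k$. For each $\alpha\in\mathcal A$, Proposition~\ref{prop:approx} gives $p^\alpha,\pi^\alpha,u^\alpha$ for the image of $\Lambda_k$ in $\Lambda(\cR_\alpha)$, with accuracy $1/k$. We regard $\pi^\alpha$ as a map on $\Lambda$, and $u^\alpha$ as a map on $\mathcal C$. Since $L_2(\cN)$ is separable, there are distinct $\alpha=\alpha_k$ and $\beta=\beta_k$ in $\mathcal A$ with $\|u^\alpha(g)-u^\beta(g)\|_2<1/k$ for all $g\in\Lambda_k$. Put
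\[
N_k=p^\alpha\cN p^\alpha,\qquad\pi_k=\pi^\alpha,\qquad u_k^1=u^\alpha,\qquad u_k^2=p^\alpha u^\beta(\cdot)p^\alpha .
\]
The algebras $N_k$ are QWEP, $\pi=(\pi_k)$ is a homomorphism, and condition (a) of Theorem~\ref{thm:key} holds.

Let $X_\alpha=(I_\alpha^\perp)^2$, a closed subgroup of $X$. Then $u_k^1(g1_Pg')=0$ if $P$ misses $X_\alpha$, and $u_k^2(g1_{P'}g')=0$ if $P'$ misses $X_\beta$. By \eqref{eq:comax}, $X_\alpha\cap X_\beta=\{0\}$. The compact sets $\{x\in X_\alpha:d(x,0)\ge\rho\}$ and $X_\beta$ are therefore at positive distance. So the sum \eqref{eq:sep} vanishes for small $\delta$, and $u_k^1,u_k^2$ are separated.

It remains to check (b). Let $I$ be the ideal of those $r\in\cR$ that lie in $I_{\alpha_k}$ for $\omega$-almost all $k$. By \eqref{eq:indep}, each nonzero element of $\cR_\alpha^2$ has an infinite conjugacy class in $\Lambda(\cR_\alpha)$. Hence $\tau\circ\pi|_A$ is the indicator function of $I\times I$, and $\varsigma$ is the Haar measure of $(I^\perp)^2$. Let $0\ne r\in\cR^{(K)}$. This element is nonzero in each $\cR_{\alpha_k}$, so the image of $\cR r$ in $\cR/I$ is infinite by \eqref{eq:indep}. Thus $r\chi\ne0$ for almost every $\chi\in I^\perp$. This says that the finite groups $H$ and $H'$ act freely $\varsigma$-almost everywhere, which is (b).

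Theorem~\ref{thm:key} now contradicts \eqref{eq:K}. This proves the first assertion. Taking $N=L(G_\beta)$ shows that each Banach isomorphism class contains $L(G_\alpha)$ for only countably many $\alpha$. So there are $2^{\aleph_0}$ classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bidual}]
Each $L(G_\alpha)$ is the range of a conditional expectation on $R^\omega$, and also on $\prod_\omega\M_k$. The latter algebra is a direct summand of $(\prod_k\M_k)^{**}$, and $\prod_k\M_k$ is complemented in $B(\ell_2)$. So both $R^\omega$ and $B(\ell_2)^{**}$ contain complemented copies of all the $L(G_\alpha)$, and Theorem~\ref{thm:continuum} applies.
\end{proof}

\begin{remark}
Let $Q$ be an injective factor of type $\mathrm{II}_\infty$ or $\mathrm{III}_\theta$, $0<\theta\le1$, with separable predual. Then $L(G_\alpha)\vt Q$ is a QWEP factor of the same type, and it contains a complemented copy of $L(G_\alpha)$. By Theorem~\ref{thm:continuum}, each of these types also contains $2^{\aleph_0}$ Banach isomorphism classes.

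Our argument does not decide whether $L(\SL_n(\Z))$ is isomorphic to $B(\ell_2)$ for $3\le n\le7$. It uses a Kazhdan subgroup with a sufficiently large center, together with a commuting free group. We also do not know whether the QWEP assumption on $N$ can be removed from Theorem~\ref{thm:continuum}.
\end{remark}

\section*{AI statement}
This manuscript, including its proofs, was produced by an AI system. It has not been refereed.

\end{document}
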